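\documentclass[a4paper,10pt]{amsart}
\usepackage[top=80pt,bottom=65pt,left=70pt,right=70pt]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{C}P}
\newcommand{\mcal}{\mathcal}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\bA}{\mathbf{A}}
\numberwithin{equation}{section}

\begin{document}

\title[Monotone symplectic manifolds of complexity three]{Bend-and-break and the fundamental group of monotone symplectic manifolds of complexity three}
\author{Claude}
\date{Autonomous unpublished manuscript}

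\begin{abstract}
We prove that an eight-dimensional closed monotone symplectic manifold with a Hamiltonian circle action is simply connected and has Todd genus one, provided that one extremal fixed component is a point, a surface, or a rational or ruled four-manifold. The same holds in every dimension for torus actions of complexity at most three. We also prove, without any group action, that a six-dimensional closed monotone symplectic manifold with a symplectic Lefschetz fibration is simply connected.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{Cho}, Cho classified the six-dimensional closed monotone symplectic manifolds with a semifree Hamiltonian circle action and found that all of them are Fano, see also \cite{KW}. Here {\em monotone} means $[\omega]=c_1(TM)$, and all manifolds are connected. The question behind this work, and behind the conjecture of Fine--Panov \cite{FP2}, is how much of the geometry of Fano manifolds follows from monotonicity alone.

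The first test is that a Fano manifold is simply connected and has Todd genus one. Monotone manifolds pass this test in dimension four \cite{OO}, and can fail it in dimension twelve \cite{Re,FP1}. Suppose that a torus $T$ acts effectively in a Hamiltonian fashion, with {\em complexity} $c=\frac12\dim M-\dim T$. Then the test is known to be passed when
\begin{itemize}
\item $\dim M=6$ and $T=S^1$, by Lindsay--Panov \cite{LP}, or
\item $c=1$, by Sabatini--Sepe \cite{SS}.
\end{itemize}
In these cases the reduced spaces have dimension at most four. The hardest part of \cite{LP} is to exclude an extremal surface of positive genus, and this is done by Seiberg--Witten theory on the reduced spaces. In this paper we give a different argument, which still works when the reduced spaces have dimension six. We call the preimage of a vertex of the moment polytope an {\em extremal fixed component}. Rational and ruled four-manifolds need not be minimal.

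\begin{theorem}\label{theorem_main}
Let $(M,\omega)$ be a closed monotone symplectic manifold with an effective Hamiltonian action of a non-trivial torus, of complexity $c$. Suppose that an extremal fixed component $Y$ is a point, a surface, or a rational or ruled four-manifold.
\begin{enumerate}
\item If $c\leq 3$, then $Y$ is a point, a sphere or a rational four-manifold. Consequently, $M$ is simply connected and has Todd genus one.
\item For any $c$, the component $Y$ is neither a torus nor ruled over a torus.
\end{enumerate}
\end{theorem}

Nothing is assumed about the weights or the other fixed components. In particular, we obtain the following.

\begin{corollary}
If an eight-dimensional closed monotone symplectic manifold has a Hamiltonian circle action whose minimum or maximum has dimension at most two, then it is simply connected and has Todd genus one.
\end{corollary}

A six-manifold without symmetry is the case of complexity three in which the torus is trivial. There a fibration can take the place of the action.

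\begin{theorem}\label{theorem_Lefschetz}
Let $(M,\omega)$ be a six-dimensional closed monotone symplectic manifold and let $\pi:M\to\Sigma$ be a symplectic Lefschetz fibration over a closed surface, possibly without critical points. Then $\Sigma\cong S^2$ and $M$ is simply connected.
\end{theorem}

These results fall short of deciding whether every monotone six-manifold is Fano, or even simply connected. Theorem \ref{theorem_main} leaves out extremal four-manifolds that are neither rational nor ruled, and extremal six-manifolds. The products $X^6\times S^2$ show that the latter case contains the whole question of simple connectivity in dimension six.

\subsection{Sketch of the proof}

We imitate Mori's bend-and-break \cite{Mo}, with finite covers in place of the Frobenius morphism. Suppose that $Y$ is a surface $\Sigma$ of genus $g\geq1$, or is ruled over $\Sigma$.
\begin{itemize}
\item ({\bf Step 1}) Count holomorphic maps $\Sigma\to M$ that induce an isomorphism of fundamental groups and are twisted by a $T$-bundle of large degree. Both the complex structure of $\Sigma$ and the flat part of the connection vary. These maps are forced into $Y$, and their count is a non-zero Euler number.
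\item ({\bf Step 2}) Concentrate the curvature at one point. The curve breaks, and the component of genus $g$ has energy at most $(c-3)(g-1)+c+2$.
\item ({\bf Step 3}) Apply this to the $d$-fold covers of $M$, where the energy of such a curve grows at least linearly in $d$.
\end{itemize}
The coefficient $c-3$ is $\frac12\dim M$, minus three for Teichm\"uller space, minus $\dim T$ for the flat connections. For Theorem \ref{theorem_Lefschetz}, Floer theory of the fibre replaces the first two steps.

Several ingredients come from earlier work. Twisting by a circle action is due to Seidel \cite{Se1}. The role of the extremal fixed component was found by McDuff--Tolman \cite{MT}, and its use in families is due to Savelyev \cite{Sa}. Integration over flat connections is familiar from the vortex equations \cite{CGMS}. Working in one field summand of quantum cohomology follows Entov--Polterovich \cite{EP}. For projective fibrations by rational surfaces, Tian \cite{Ti} proved a non-vanishing result related to Proposition \ref{proposition_section}.

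Section \ref{secPre} fixes notation and describes the relevant curves in $Y$. Steps 1 and 2 are carried out in Section \ref{secTorus}, and their analogue for fibrations in Section \ref{secLef}. Both theorems are proved in Section \ref{secMain}.

\section{Notations and Preliminaries}\label{secPre}

We refer to \cite{MS} for transversality, compactness and pseudocycles. By monotonicity, no virtual techniques are needed.

\subsection{Notations}

In this section and the next, $(M,\omega,T,Y)$ is as in Theorem \ref{theorem_main}, and $Y$ is equal to, or ruled over, a closed oriented surface $\Sigma$ of genus $g\geq1$. We write
\begin{itemize}
\item $2n=\dim M$ and $r=\dim T$, so that $c=n-r$.
\item $\mu$ : the moment map with $\mu(Y)=0$.
\item $\xi\in\ft$ : a lattice vector such that $H=\langle\mu,\xi\rangle$ is non-negative and vanishes exactly on $Y$.
\item $\nu=\bigoplus_\alpha\nu_\alpha$ : the normal bundle of $Y$, split according to the weights $\alpha$. We put $n_\alpha=\mathrm{rank}_\C\,\nu_\alpha$ and $w_\alpha=\langle\alpha,\xi\rangle>0$. The weights span $\ft^*$ because the action is effective.
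\item $\sigma$ : an area form on $\Sigma$ of total area one.
\item $D\subset\Sigma$ : a closed disc, identified with the unit disc in $\C$, with centre $z_0$.
\end{itemize}

\subsection{Extremal fixed components}

\begin{lemma}\label{lemma_basic}
The following hold.
\begin{enumerate}
\item $\pi_1(Y)\to\pi_1(M)$ is an isomorphism, and $Y$ and $M$ have the same Todd genus.
\item $H_T^*(M;\Q)\to H_T^*(Y;\Q)$ is surjective.
\item The action lifts to every cover of $M$. There is a smooth $T$-invariant map $f:M\to\Sigma$ whose restriction to $Y$ is homotopic to the identity or to the ruling, respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
Statements (1) and (2) hold for any extremal fixed component. They follow from \cite{Li}, from the localization formula for the $\chi_y$-genus (see \cite{LP}), and from the equivariant perfection of $H$ \cite{Ki}.

Since there is a fixed point, the orbits are null-homotopic. So the action lifts to the universal cover $\widetilde M$, where it commutes with the deck group. Give $\Sigma$ a hyperbolic or flat metric. By (1) there is a smooth map $\widetilde M\to\widetilde\Sigma$ that is equivariant for $\pi_1(M)\cong\pi_1(\Sigma)$. Averaging it over $T$ by the centre of mass in $\widetilde\Sigma$ gives a map that descends to $f$.
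\end{proof}

\subsection{Teichm\"uller space}

Let $\mcal T$ be the Teichm\"uller space of $\Sigma$. Its complex dimension is $t=3g-3$ if $g\geq2$, and $t=1$ if $g=1$. Choose a smooth family $(j_\tau)_{\tau\in\mcal T}$ of representatives. Since $\mcal T$ is contractible, we can choose holomorphic discs in $(\Sigma,j_\tau)$ smoothly in $\tau$ and move them to $D$ by isotopies. Thus we may assume that every $j_\tau$ is standard on $D$.

\begin{lemma}[\cite{SY,Tr}]\label{lemma_proper}
For each $C$, the set of $\tau$ for which some map $(\Sigma,j_\tau)\to\Sigma$ homotopic to the identity has Dirichlet energy at most $C$ is relatively compact in $\mcal T$. Here the metric on the target is fixed.
\end{lemma}

\subsection{Curves in the extremal component}

Fix a generic compatible almost complex structure $J_Y$ on $Y$. A {\em base curve} is a pair $(\tau,v)$, where $v:(\Sigma,j_\tau)\to(Y,J_Y)$ is holomorphic and $f\circ v\simeq\mathrm{id}$.

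\begin{lemma}\label{lemma_Y}
Base curves exist. Let $a_0$ be their least area, and let $A\in H_2(Y)$ be the class of a base curve of area $a_0$. Then the base curves in class $A$ form a regular, closed, oriented moduli space $\mcal M_Y$ of dimension $2m\leq4$. Moreover, there is a class $\beta\in H^{2m}(Y;\Q)$ with
\[
\langle\ev^*\beta,[\mcal M_Y]\rangle\neq0,\qquad \ev(\tau,v)=v(z_0).
\]
\end{lemma}

\begin{proof}
Suppose that $Y=\Sigma$. Then $\mcal M_Y$ is a point if $g\geq2$, and the torus of translations if $g=1$. It is regular because $T_\tau\mcal T\cong H^1(\Sigma,T\Sigma)$. The claim follows.

Suppose that $Y$ is ruled, with fibre class $\phi$ and canonical class $K$. Its exceptional classes are $E_i$ and $\phi-E_i$. A class $A'$ with $A'\cdot\phi=1$ and $A'\cdot E_i=m_i$ has adjunction genus $g-\sum m_i(m_i-1)/2$. A base curve meets $\phi$ once, so it is simple. It is therefore embedded, and all $m_i\in\{0,1\}$.

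Let $A'\cdot\phi=1$ and $m_i\in\{0,1\}$, and put $\delta(A')=\frac12(A'\cdot A'-K\cdot A')$. If $\delta(A')\geq0$, then Taubes' theorem and the wall crossing formula give
\[
\mathrm{Gr}(A')=\pm(1+A'\cdot\phi)^g=\pm2^g,
\]
where $\mathrm{Gr}$ counts embedded curves through $\delta(A')$ points \cite{Ta,LL1,LL2}. The curves counted are connected. Indeed, a second component would be a fibre or an exceptional sphere $E$ disjoint from the rest, and this would give $A'\cdot\phi=0$ or $A'\cdot E=-1$. So they have genus $g$. A degree one map between surfaces of genus $g$ is homotopic to a diffeomorphism. Hence each such curve is the image of a base curve, which is unique for $g\geq2$ and unique up to translation for $g=1$.

In particular base curves exist, and $a_0$ is attained by Gromov compactness. Genericity gives regularity and $\delta(A)\geq0$. Since $\delta(A-\phi)=\delta(A)-2$, minimality gives $\delta(A)\leq1$. Minimality also excludes bubbling, so $\mcal M_Y$ is compact by Lemma \ref{lemma_proper}.

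If $g=1$, then $m=\delta(A)+1$, and $\ev_*[\mcal M_Y]$ is $\pm2A$ or $\pm2[Y]$. If $g\geq2$, then $m=\delta(A)$. For $m=0$ take $\beta=1$. For $m=1$, the evaluation $\mcal M_Y\times\Sigma\to Y$ has degree $\pm2^g$. Its composition with $f$ is homotopic to the projection to $\Sigma$, because the self-maps of $\Sigma$ homotopic to the identity form a contractible space. Since $A\cdot\phi=1$, the degree equals $\langle\ev^*\mathrm{PD}(A),[\mcal M_Y]\rangle$.
\end{proof}

\section{Curves of small energy : torus actions}\label{secTorus}

For a closed one-form $a\in\Omega^1(\Sigma;\ft)$ and a map $u:\Sigma\to M$, let $d_au$ denote the derivative of $u$ with respect to the flat connection $d+a$. The aim of this section is the following.

\begin{proposition}\label{proposition_break}
Let $J_0$ be any $T$-invariant compatible almost complex structure on $M$. Then there are $\tau\in\mcal T$, a closed form $a\in\Omega^1(\Sigma;\ft)$ and a map $u:\Sigma\to M$ with $f\circ u\simeq\mathrm{id}$, such that $d_au\circ j_\tau=J_0\circ d_au$ and
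\[
\frac12\int_\Sigma|d_au|^2\leq(c-3)(g-1)+c+2.
\]
\end{proposition}

\subsection{Counting twisted curves}

Choose a space $V$ of closed $\ft$-valued one-forms that vanish on $D$ and map isomorphically onto $H^1(\Sigma;\ft)$. The forms in $V$ with integral periods come from gauge transformations $\Sigma\to T$ equal to $1$ on $D$. Dividing by them gives a torus $\mcal J$ of dimension $2rg$ and the Poincar\'e $T$-bundle over $\Sigma\times\mcal J$. It carries the flat connection $d+a$ over $\Sigma\times\{a\}$.

For positive integers $k$ and $N$, put $B=\mcal J\times\p^N$. Let $P\to\Sigma\times B$ be the product of
\begin{itemize}
\item the Poincar\'e bundle,
\item the $T$-bundle induced by $\xi$ from the Hopf bundle over $\p^N$, and
\item the $T$-bundle induced by $\xi$ from a circle bundle of degree $-k$ over $\Sigma$.
\end{itemize}
Our sign convention is that the line bundle $P^\alpha$ associated to a weight $\alpha$ has degree $-kw_\alpha$ on $\Sigma$. Set $E=P\times_TM$, and let $c_1^v$ be its vertical first Chern class. Invariant functions on $M$, the map $f$ and equivariant cohomology classes all pass to $E$.

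A curve in $\mcal M_Y$ defines a section of $E$ over each $\Sigma\times\{b\}$. Let $\bA\in H_2(E;\Q)$ be its class. Since $c_1^v(\bA)=c_1(TM)(A)-k\sum n_\alpha w_\alpha$, for large $k$ we may define $N>0$ by
\begin{equation}\label{equation_index}
t+rg+N+n(1-g)+c_1^v(\bA)=m.
\end{equation}

\begin{definition}
A {\em datum} consists of a fibrewise compatible almost complex structure $J$ on $E$, and a Hamiltonian connection $\nabla$ in the direction of $\Sigma$ that is induced from $P$ outside $D$. A {\em solution} is a triple $(\tau,b,u)$, where $u$ is a section over $\Sigma\times\{b\}$ in class $\bA$ with
\[
\nabla u\circ j_\tau=J\circ\nabla u,\qquad f\circ u\simeq\mathrm{id}.
\]
In a {\em stable solution}, trees of holomorphic spheres in the fibres may be attached to $u$, and $\bA$ is the total class.
\end{definition}

By Lemma \ref{lemma_basic}, choose $\widetilde\beta\in H^{2m}_T(M;\Q)$ restricting to $\beta\otimes1$ on $Y$.

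\begin{lemma}\label{lemma_count}
For a generic datum, evaluation of solutions at $z_0$ is a $2m$-dimensional pseudocycle in $E$. Its pairing $I_k$ with $\widetilde\beta$ is independent of the datum. If $I_k\neq0$, then every datum has a stable solution.
\end{lemma}

\begin{proof}
Apart from the non-compactness of $\mcal T$, this is the construction of \cite[Chapter 8]{MS} with parameters. The energy $\frac12\int|\nabla u|^2$ is bounded in terms of $\bA$ and the curvature of $\nabla$, independently of $\tau$. Write $\nabla$ as a $T$-connection plus a Hamiltonian term $X$ supported over $D$. Since $f$ is invariant,
\begin{equation}\label{equation_f}
|d(f\circ u)|\leq C(|\nabla u|+|X|).
\end{equation}
The $L^2$-bound on $X$ does not depend on $\tau$, because $j_\tau$ is standard on $D$. By Lemma \ref{lemma_proper}, $\tau$ stays in a compact set, uniformly on compact families of data. So the space of stable solutions is compact.

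For generic data the solutions form an oriented manifold, of dimension $2m$ by \eqref{equation_index}. Every non-constant holomorphic sphere in a fibre has positive Chern number. After multiple covers and repeated components are replaced by simple ones, the strata with bubbles therefore have codimension at least two. The same holds for generic paths of data, which proves invariance. The last assertion follows by approximating a datum by generic ones and using compactness.
\end{proof}

\subsection{Localization at the extremal component}

Extend $J_Y$ to an invariant compatible almost complex structure $J$ on $M$. Give the circle bundle over $\Sigma$ a connection whose curvature is a constant multiple of $\sigma$. With the flat connections $d+a$, this defines the {\em standard datum}. Its equation does not depend on the point of $\p^N$. The coupling form over $\Sigma\times\{b\}$ is the closed form
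\[
\Omega=\omega(\nabla\cdot,\nabla\cdot)+kH\sigma,
\]
which restricts to $\omega|_Y$ on $\Sigma\times Y$. Hence a stable solution satisfies
\begin{equation}\label{equation_energy}
\int_\Sigma\Big(\frac12|\nabla u|^2+kH(u)\Big)\sigma+(\text{area of the spheres})=a_0,
\end{equation}
where norms on $\Sigma$ are taken in the metric given by $\sigma$ and $j_\tau$.

\begin{lemma}\label{lemma_localization}
For large $k$, every stable solution for the standard datum has no spheres and takes values in $Y$. The space of stable solutions is $\mcal M_Y\times B$.
\end{lemma}

\begin{proof}
Take any sequence of stable solutions, with sections $u_k$ and $k\to\infty$. It is enough to prove the first assertion along a subsequence. By \eqref{equation_energy} and Lemma \ref{lemma_proper}, we may assume that $\tau_k\to\tau$. Regard the left side of \eqref{equation_energy} as the mass of a measure $\lambda_k$ on $\Sigma$, with the spheres as atoms. We may assume that $\lambda_k$ converges weakly to a measure $\lambda$ of mass $a_0$.

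\smallskip
\noindent{\bf (1) The measure $\lambda$ has no atoms.}
Embed $Y$ isometrically in some $\R^L$, and extend $J_Y$ to a smooth matrix-valued function $\widehat J$ on $\R^L$. Let $G:M\to\R^L$ be a smooth invariant map that agrees near $Y$ with the normal projection to $Y$. At points of $Y$ we have
\begin{equation}\label{equation_G}
dG\circ J=\widehat J\circ dG,\qquad\|dG\|\leq1.
\end{equation}
The maps $v_k=G\circ u_k$ are bounded in $W^{1,2}$. Let $v$ be a weak limit. By \eqref{equation_energy}, $H(u_k)\to0$ in $L^1$, and we may assume that it does so almost everywhere. Thus $v$ takes values in $Y$. By \eqref{equation_G} and the Cauchy--Schwarz inequality,
\[
dv_k\circ j_{\tau_k}-\widehat J(v_k)\,dv_k\longrightarrow0\quad\text{in }L^1.
\]
So $dv\circ j_\tau=\widehat J(v)\,dv$. In a holomorphic coordinate $x+iy$, this gives
\[
\Delta v=\partial_y(\widehat J(v))\,\partial_xv-\partial_x(\widehat J(v))\,\partial_yv.
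\]
The right side is a sum of Jacobians, so $v$ is continuous by Wente's lemma. It is then smooth by elliptic regularity, see \cite{He}.

Weak $W^{1,2}$-limits preserve the action on fundamental groups \cite{SY}. Applying this to $f\circ u_k$, we get $f\circ v\simeq\mathrm{id}$. So $(\tau,v)$ is a base curve, and its energy is at least $a_0$. On the other hand, \eqref{equation_G}, Egorov's theorem and weak lower semicontinuity give $\lambda\geq\frac12|dv|^2\sigma$. Comparing masses, we find that equality holds. This proves (1).

\smallskip
\noindent{\bf (2) There are no spheres for large $k$, $\sup H(u_k)\to0$, and $\sup|\nabla u_k|^2=o(k)$.}
By (1), the $\lambda_k$-mass of discs of radius $k^{-1/2}$ tends to zero uniformly. A sphere has area at least one, so there are none for large $k$.

Now take any sequence of such discs and rescale them to unit size. In radial gauge the rescaled connections are bounded in $C^\infty$, and the rescaled sections have energy tending to zero. A subsequence therefore converges in $C^1_{\mathrm{loc}}$ to a horizontal section. The integral of $H$ over the rescaled discs also tends to zero, so the limit lies in $Y$. Since the centres were arbitrary, (2) follows.

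\smallskip
\noindent{\bf (3) The section $u_k$ lies in $Y$ for large $k$.}
Identify a neighborhood of $Y$ equivariantly with a disc bundle in $\nu$, carrying the symplectic form defined by an invariant unitary connection. By (2) we can write $u_k=(v_k,s)$, where $s$ is a small section of $\bigoplus v_k^*\nu_\alpha\otimes P^\alpha$. In this model $H\geq\epsilon|s|^2$ for some $\epsilon>0$, and
\[
\omega(\nabla u_k,\nabla u_k)=v_k^*\omega+\omega_\nu(\nabla s,\nabla s)+O(|s|^2|\nabla u_k|^2).
\]
Since $J=J_Y\oplus J_\nu+O(|s|)$, the equation gives $|\bar\partial s|\leq C|s||\nabla u_k|$. Thus $\omega_\nu(\nabla s,\nabla s)\geq-C|s|^2|\nabla u_k|^2\sigma$. All constants here are independent of $k$. The sections $u_k$ and $v_k$ are homotopic, so
\[
0=\int_\Sigma(u_k^*\Omega-v_k^*\omega)\geq\int_\Sigma|s|^2\big(\epsilon k-C|\nabla u_k|^2\big)\sigma.
\]
By (2), this forces $s=0$ for large $k$.

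\smallskip
Finally, a solution with values in $Y$ is a base curve, because $T$ acts trivially on $Y$. Its class is $A$ by Lemma \ref{lemma_basic} (2), since $H_2(Y)$ is torsion free.
\end{proof}

\begin{proposition}\label{proposition_nonzero}
For large $k$, we have $I_k\neq0$.
\end{proposition}

\begin{proof}
At a solution in $Y$, the linearized operator commutes with $T$. The weights lie in an open half space, so the operator splits into the one for $\mcal M_Y$ and Cauchy--Riemann operators $D_\alpha$ on $v^*\nu_\alpha\otimes P^\alpha$. Each $D_\alpha$ is complex linear because $\alpha\neq0$. As $\mcal M_Y\times\mcal J$ is compact, the Bochner formula gives $\|D_\alpha s\|^2\geq(\epsilon k-C)\|s\|^2$. So $D_\alpha$ is injective for large $k$.

It follows that $\mcal M_Y\times B$ is cut out cleanly, with a complex obstruction bundle $\mathrm{Ob}$ of rank $rg+N$. The obstruction bundle formula \cite[Section 7.2]{MS} gives
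\[
I_k=\int_{\mcal M_Y\times B}\ev^*\beta\cup e(\mathrm{Ob}).
\]
The class $\ev^*\beta$ has top degree on $\mcal M_Y$, so we only need the restriction of $\mathrm{Ob}$ to $\{(\tau,v)\}\times B$. It equals $\bigoplus W_\alpha\otimes\mcal L^{w_\alpha}$, where $W_\alpha\to\mcal J$ is the bundle of cokernels of $D_\alpha$, and $x=c_1(\mcal L)$ generates $H^2(\p^N;\Z)$.

Let $\theta_\alpha$ be the pull-back of the theta class under $\alpha:\mcal J\to H^1(\Sigma;\R/\Z)$. The index theorem for families gives
\[
\mathrm{ch}(W_\alpha)=\rho_\alpha+n_\alpha\theta_\alpha,\qquad\text{and hence}\qquad c(W_\alpha)=\exp(n_\alpha\theta_\alpha).
\]
The rank $\rho_\alpha$ depends only on $A$ and $k$, and exceeds $g$ for large $k$. Therefore
\[
e(\mathrm{Ob})|_B=\prod_\alpha(w_\alpha x)^{\rho_\alpha}\cdot\exp(\Theta/x),\qquad\Theta=\sum_\alpha\frac{n_\alpha}{w_\alpha}\theta_\alpha,
\]
and we obtain
\[
I_k=\pm\langle\ev^*\beta,[\mcal M_Y]\rangle\cdot\prod_\alpha w_\alpha^{\rho_\alpha}\cdot\int_{\mcal J}\frac{\Theta^{rg}}{(rg)!}.
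\]
The class $\Theta$ is represented by a constant form on $H^1(\Sigma;\R)\otimes\ft$, namely the tensor product of the intersection form with $\sum(n_\alpha/w_\alpha)\,\alpha\otimes\alpha$. The latter form is positive definite, because all $w_\alpha>0$ and the weights span $\ft^*$. So $\Theta$ is a symplectic class, and $I_k\neq0$ by Lemma \ref{lemma_Y}.
\end{proof}

\subsection{Breaking the curve}

\begin{proof}[Proof of Proposition \ref{proposition_break}]
Fix $k$ with $I_k\neq0$. Let $Q\to S^2\times\p^N$ be defined like $E$, with $S^2=\C\cup\{\infty\}$ in place of $\Sigma$ and without the Poincar\'e bundle. Equip $Q$ with $J_0$ and with a Hamiltonian connection along $S^2$ that is trivial over $\{|z|\geq1\}$ and generic over $\{|z|<1\}$. The moduli spaces of holomorphic sections, with parameter in $\p^N$, are then regular \cite[Section 8.3]{MS}. So every holomorphic section $u'$ over any $S^2\times\{\mathrm{pt}\}$ satisfies
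\begin{equation}\label{equation_bubble}
n+c_1^v(u')+N\geq0.
\end{equation}
Note that neither $\mcal T$ nor $\mcal J$ enters this inequality.

For $0<\epsilon<1$, define a datum on $E$ as follows. Over $D$, pull back the structures on $Q$ by $z\mapsto z/\epsilon$. Over $\Sigma\setminus\{|z|<\epsilon\}$, use $J_0$ and the flat connections $d+a$. The two definitions agree on the overlap because $a$ vanishes on $D$. By Lemma \ref{lemma_count}, each of these data has a stable solution.

The integral of the curvature and the $L^2$-norm of the Hamiltonian term are invariant under rescaling. So the energies are bounded as $\epsilon\to0$, and $\tau$ stays in a compact set by \eqref{equation_f}. By Gromov compactness, a subsequence converges to a broken curve consisting of
\begin{itemize}
\item a map $u:\Sigma\to M$ with $d_au\circ j_\tau=J_0\circ d_au$, for some $\tau$ and $a$,
\item a holomorphic section $u'$ of $Q$, and
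\item finitely many holomorphic spheres in fibres.
\end{itemize}
All components other than $u$ have genus zero, so $f\circ u\simeq\mathrm{id}$. The total vertical Chern number is $c_1^v(\bA)$, and the spheres contribute non-negatively. By \eqref{equation_bubble} and \eqref{equation_index},
\begin{align*}
c_1(TM)[u]&\leq c_1^v(\bA)+n+N\\
&=m-t-rg+n(g-1)+n\\
&\leq(c-3)(g-1)+c+2,
\end{align*}
where we used $t\geq3g-3$ and $m\leq2$. Since $a$ is closed, $\omega(d_au,d_au)$ differs from $u^*\omega$ by the exact form $\pm d\langle\mu(u),a\rangle$. Hence the energy of $u$ is $\omega[u]=c_1(TM)[u]$.
\end{proof}

\section{Curves of small energy : Lefschetz fibrations}\label{secLef}

A {\em symplectic Lefschetz fibration} $\pi:M^6\to\Sigma$ has connected fibres, which are symplectic away from the critical points, and has distinct critical values. Near each critical point, $\pi=z_1^2+z_2^2+z_3^2$ in oriented complex charts in which $\omega$ is K\"ahler. There is then an $\omega$-tame almost complex structure, standard near the critical points, for which $\pi$ is holomorphic. We call it {\em adapted}.

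\begin{proposition}\label{proposition_section}
Let $(M,\omega,\pi)$ be as in Theorem \ref{theorem_Lefschetz}. For every adapted $J$, there is a $J$-holomorphic section of area at most two.
\end{proposition}

A regular fibre $F$ has trivial normal bundle, so it is monotone. It is therefore symplectomorphic to a del Pezzo surface with an anticanonical K\"ahler form \cite{OO,McD}. Let $QH$ be its quantum cohomology over $\C$, with all Novikov variables set to one. Quantum multiplication by $c_1(F)$ has an eigenvalue $\rho>0$ of algebraic multiplicity one \cite{HKLY}. Let $e$ be the corresponding idempotent. It is a polynomial in $c_1(F)$, so it is invariant under symplectomorphisms, and $e\cdot QH=\C e$.

We use the field theory of fixed point Floer homology for the simply connected monotone manifold $F$, see \cite{Se2,Pe}. It has the following properties.
\begin{itemize}
\item The mapping torus of a symplectomorphism $\varphi$ has a finite-dimensional $\Z/2$-graded Floer homology $HF(\varphi)$. We have $HF(\mathrm{id})=QH$, and $HF(\varphi^{-1})$ is dual to $HF(\varphi)$.
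\item For a Lefschetz fibration with fibre $F$ over a compact connected surface, counting holomorphic sections gives an element of the tensor product of the Floer homologies of the boundary components. It is invariant under deformation, and gluing corresponds to contraction.
\item A polynomial in $c_1(F)$ can be inserted at any point of the base. The result does not depend on the point, and insertions multiply by the quantum product.
\end{itemize}
Put $L(\varphi)=e\cdot HF(\varphi)$. Call a fibration {\em good} if its invariant with $e$ inserted is non-zero.

\begin{lemma}\label{lemma_lines}
Each $L(\varphi)$ is one-dimensional, and every fibration without critical points is good.
\end{lemma}

\begin{proof}
Consider the bundle over the torus with monodromies $\varphi$ and $\mathrm{id}$, and cut it open in the two directions. This shows that the supertrace of $e$ on $HF(\varphi)$ equals that of $e\varphi^*$ on $QH$, which is one. So $L(\varphi)\neq0$.

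The duality between $L(\varphi)$ and $L(\varphi^{-1})$ factors through the pair-of-pants product, which takes values in $\C e$. Hence every non-zero homogeneous $x\in L(\varphi)$ has an inverse $y\in L(\varphi^{-1})$. For $x'\in L(\varphi)$ we get $x'=(x'y)x\in\C x$. So $L(\varphi)$ is a line, and all products $L(\varphi)\otimes L(\psi)\to L(\varphi\psi)$ are non-zero.

Thus bundles over discs, annuli and pairs of pants are good. Since each $L(\varphi)$ is a line, a glued fibration is good if and only if all of its pieces are good.
\end{proof}

\begin{lemma}\label{lemma_node}
Every fibration over a disc with one critical point is good.
\end{lemma}

\begin{proof}
Up to deformation, such a fibration is determined by the pair consisting of $F$ and the vanishing cycle. The class of the vanishing cycle is a root in $c_1(F)^\perp$. Dehn twists realize the Weyl group, and homologous Lagrangian spheres in $F$ are related by a symplectomorphism \cite{BLW}. So it suffices to treat one vanishing cycle for each irreducible component of the root system. There are no roots for $\p^2$ or its one-point blow-up. The root system is $A_2+A_1$ in degree six, and is irreducible in all other cases.

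Let $W$ be a del Pezzo threefold with $c_1(W)=2h$ and $F\in|h|$, see \cite{IP}. We use
\[
V_1,\dots,V_5,\qquad\text{the flag threefold},\qquad(\p^1)^3,\qquad V_7,\qquad\p^3.
\]
A general pencil in $|h|$ is Lefschetz, and its vanishing cycles span the orthogonal complement of $H^2(W;\Q)$ in $H^2(F;\Q)$. Every component of every root system occurs in this way. In degree six, the flag threefold gives $A_2$ and $(\p^1)^3$ gives $A_1$.

Let $X\to\p^1$ be the blow-up of $W$ along the base curve. A section $S$ has $c_1(X)[S]=1+h\cdot S$, and $h$ is nef. Consider the element of $QH$ obtained by evaluating sections in a general fibre. Sections with Chern number $0$, $1$, $2$ contribute to $H^4$, $H^2$, $H^0$, respectively.
\begin{itemize}
\item There are no sections with Chern number zero.
\item Those with Chern number one are the fibres of the exceptional divisor. They are regular and sweep out the base curve, so they contribute $c_1(F)$.
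\item Those with Chern number two through a general point come from the lines of $W$ through that point. These are free, so they contribute a number $\ell\geq0$. No reducible curve contributes, because $F$ contains only finitely many lines.
\end{itemize}
Since $e\cdot(c_1(F)+\ell)=(\rho+\ell)e\neq0$, the fibration $X$ is good. Hence so is its restriction to a small disc around each critical value.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition_section}]
By Lemmas \ref{lemma_lines} and \ref{lemma_node}, $\pi$ is good. So for some class $S$, the count of sections with one insertion from $H^*(F)$ is non-zero. If $g$ is the genus of $\Sigma$, the moduli space has dimension
\[
4(1-g)+2c_1^v(S)=2c_1(TM)(S),
\]
and this is at most $\dim F=4$. By compactness, $S$ is represented by a $J$-holomorphic section together with curves in fibres. The section has area at most $\omega(S)=c_1(TM)(S)\leq2$.
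\end{proof}

\section{Main Theorems}\label{secMain}

\begin{proof}[Proof of Theorem \ref{theorem_main}]
Suppose that $Y$ is equal to, or ruled over, a surface $\Sigma$ of genus $g\geq1$. Fix an invariant compatible $J_0$, a map $f$ as in Lemma \ref{lemma_basic}, and a metric on $\Sigma$ with area form $\sigma$. Let $C=\sup\|df\|$.

For $d\geq1$, choose a connected $d$-fold cover $\Sigma_d\to\Sigma$. It has genus $1+d(g-1)$. Let $M_d$ be the corresponding cover of $M$. It is monotone, and the lifted action has complexity $c$. The preimage of $Y$ is an extremal fixed component, which is equal to, or ruled over, $\Sigma_d$. The lift $f_d:M_d\to\Sigma_d$ is invariant and satisfies $\|df_d\|\leq C$ for the lifted metrics.

Apply Proposition \ref{proposition_break} to $M_d$ and the lift of $J_0$. For the resulting map $u$, the composition $f_d\circ u$ has degree one, and its derivative is $df_d\circ d_au$. Therefore
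\[
d=\mathrm{Area}(\Sigma_d)\leq\frac12\int|d(f_d\circ u)|^2\leq C^2\big(d(c-3)(g-1)+c+2\big).
\]
Letting $d\to\infty$, we obtain $(c-3)(g-1)>0$. So $g\geq2$ and $c\geq4$. This proves (2).

It also shows that, for $c\leq3$, the component $Y$ is a point, a sphere or a rational four-manifold. Each of these is simply connected and has Todd genus one. By Lemma \ref{lemma_basic} (1), the same is true of $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_Lefschetz}]
Fix an adapted $J$ and an area form $\sigma$ on $\Sigma$ of total area one. For small $\epsilon>0$, the form $\omega-\epsilon\pi^*\sigma$ still tames $J$.

Suppose that $\Sigma$ has positive genus, and pull $\pi$ back to a connected $d$-fold cover of $\Sigma$. The total space is monotone. Every section that is holomorphic for the lift of $J$ has area at least $\epsilon d$. For $d>2/\epsilon$, this contradicts Proposition \ref{proposition_section}. Hence $\Sigma\cong S^2$.

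The fundamental group of a Lefschetz fibration over $S^2$ is a quotient of that of its fibre. Since $F$ is simply connected, so is $M$.
\end{proof}

\end{document}
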